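# The quenched crossing speed exists for planar Brownian motion in a Poissonian potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider planar Brownian motion killed by a truncated isotropic Poissonian potential and conditioned to reach a remote point. We prove that, for almost every environment, it travels at a deterministic positive speed. We also prove that the quenched Lyapunov exponent is a $C^1$ function of the energy, and that Brownian motion with any supercritical drift satisfies a quenched law of large numbers. There is no restriction on the strength or density of the obstacles. The same conclusions hold in every dimension in which the free energy has polynomial fluctuations.

## 1. Introduction

Let $\omega$ be a Poisson process of intensity $\nu>0$ in $\mathbb R^d$, $d\ge2$, with law $\mathbb P$. Let $W\ge0$ be bounded, measurable, radial, compactly supported and not a.e. zero. Fix $M\in(0,\infty)$ and put
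$$V(x)=M\wedge\sum_{z\in\omega}W(x-z).$$
The choice $W=M\mathbf 1_{\text{ball}}$ gives the continuum version of a Bernoulli potential.

Let $Z$ be Brownian motion and $H(y)$ its hitting time of the closed unit ball $B(y)$. For $\lambda\ge0$ set
$$e_\lambda(x,y)=E_x\Big[e^{-\int_0^{H(y)}(\lambda+V)(Z_s)\,ds};\,H(y)<\infty\Big].$$
Let $Q^\lambda_y$ be the corresponding normalised measure on paths from $0$. Thus $Q^0_y$ is the law of the killed motion conditioned to reach $B(y)$.

### Previous results

Sznitman's shape theorem [S96, S98] states that $-|y|^{-1}\log e_\lambda(0,y)\to\alpha(\lambda)$ almost surely and in $L^1$. The function $\alpha$ is deterministic, positive, continuous and concave, and $\alpha(\lambda)\ge\sqrt{2\lambda}$. Sznitman [S95] also proved that the expected crossing time grows at most linearly.

Whether $H(y)/|y|$ converges has remained open, both here and on the lattice. Kosygina [K, Remark 1.3], who studies quenched and annealed speeds on $\mathbb Z$, calls the existence of the quenched velocity for $d\ge2$ "a largely open problem". The following was known.

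- On the lattice the *annealed* speed exists [KM, IV2].
- On the lattice a quenched law of large numbers holds at weak disorder in $d\ge4$. The other cases are listed as open in [IV1, §1.2]. In $d=2$ the disorder is always strong [Zy].
- By concavity, $\alpha$ is differentiable outside a countable set of $\lambda>0$, and the speed exists at points of differentiability. This covers no prescribed value of $\lambda$. It says nothing at $\lambda=0$, which is the crossing problem itself.

The zero-temperature analogue is the Hammersley–Welsh problem on the length of geodesics. There differentiability can fail [SZ], so it does not follow from subadditivity. The recent differentiability theorems for planar limit shapes [O, JRS] concern the dependence on direction, which is trivial in our isotropic model.

### New results

**Theorem A.** Let $d=2$. Then $\alpha\in C^1([0,\infty))$ and $\alpha'>0$. For every $\lambda\ge0$, almost surely,
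$$\lim_{|y|\to\infty}E_{Q^\lambda_y}\Big|\frac{H(y)}{|y|}-\alpha'(\lambda)\Big|=0. \tag{1}$$
In particular the quenched crossing speed exists and equals $1/\alpha'(0)$.

**Corollary B.** Let $d=2$ and $|h|>\alpha(0)$, and define $\lambda_h$ by $\alpha(\lambda_h)=|h|$. Almost surely, under the probability measure proportional to $\exp(h\cdot Z_t-\int_0^tV(Z_s)ds)\,dP_0$,
$$\frac{Z_t}{t}\longrightarrow\frac{1}{\alpha'(\lambda_h)}\frac h{|h|}\quad\text{in probability.}$$

Both follow from a general statement. Write $\|Y\|=\inf\{u>0:\mathbb Ee^{|Y|/u}\le2\}$, and consider the condition

**(P)** For some $\beta>0$, $\ \|\log e_\lambda(0,ne_1)+\alpha(\lambda)n\|\ge n^\beta$ for arbitrarily large $n$.

Call $U(x,\omega)\in[0,1]$ *admissible* if it is measurable, covariant under Euclidean motions, and determined by $\omega\cap B(x,r_0)$ for some $r_0$. If $\lambda=0$, we also require that $U(x,\omega)=0$ when this set is empty. For a path $\pi$ let $A(\pi)=\int U(\pi_s,\omega)\,ds$.

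**Theorem C.** Condition (P) always holds if $d=2$. Suppose that $d\ge2$ and that (P) holds at $\lambda$. For each admissible $U$ there is a constant $m$ such that, for each $\varepsilon>0$ and some $c>0$, almost surely for all large $|y|$,
$$Q^\lambda_y\big(|A-m|y||>\varepsilon|y|\big)\le e^{-c|y|}.$$
Moreover $\alpha$ is differentiable at $\lambda$, and (1) holds.

The proof uses isotropy in an essential way. It does not settle the lattice problem, and for $d\ge3$ we do not verify (P).

### Idea of the proof

If Theorem C failed, two "phases" of long paths with different densities of $A$ would have the same free energy. At a sequence of scales we construct a local environment, a *highway*, whose probability is bounded below. A BK-type inequality shows that any two polymers that profit from a highway meet near both of its ends. They therefore have comparable statistics in its middle. Planting highways forces both phases to use them with positive frequency, which is a contradiction.

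Several ideas are borrowed. Record scales, chaining over parabolic boxes, and the existence of atypically cheap crossings appear in the work of Basu, Sidoravicius and Sly [BSS] on isotropic first-passage percolation; see also [AB]. Proposition 3 follows ideas of [A, S96, NP, W]. Planting is a large-scale form of the modification argument of van den Berg and Kesten [BK]. The BK inequality also enters the differentiability proof of [JRS], and versions for integrable polymers appear in [GHZ]. We prove everything we need of this kind.

## 2. Preliminaries

Fix $\lambda\ge0$ and an admissible $U$. Take $r_0\ge1$ so large that $W$ is also supported in $B(0,r_0)$. We drop $\lambda$ from the notation and write $x=(x_1,x_\perp)$. Unless indicated, $c$ and $C$ depend only on these data.

The *weight* of a path is $\mathrm{wt}(\pi)=\exp(-\int(\lambda+V)(\pi_s)ds)$. Let $\mu_{x,y}$ be the Brownian bridge measure from $x$ to $y$, multiplied by the heat kernel and by $\mathrm{wt}$, and integrated over the duration. Its mass is the Green function $g(x,y)$. The *polymer* from $x$ to $y$ is $Q_{x,y}=\mu_{x,y}/g(x,y)$. A superscript $s$ means that weights are multiplied by $e^{sA}$.

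We use the strong Markov property, time reversal of $\mu_{x,y}$, and Harnack's inequality for bounded potentials on balls of bounded radius. For Poisson processes we use the FKG inequality and the perturbation formula [LP].

Define
$$a(x,y)=-\log\inf_{u\in B(x)}e(u,y),$$
$$X(x,y)=a(x,y)-\alpha|y-x|,\qquad T(x,y)=a(x,y)-\alpha(y_1-x_1).$$
Both $a$ and $T$ satisfy the triangle inequality and increase with $\omega$. Also $0\le a\le C(1+|x-y|)$ and $|a+\log e|\le C$. The law of $X(x,y)$ depends only on $|x-y|$. We have $T(x,y)=X(x,y)+b(y-x)$, where
$$b(x)=\alpha(|x|-x_1)\ge\frac{\alpha|x_\perp|^2}{2|x|},\qquad b(x)\le\frac{\alpha|x_\perp|^2}{2x_1}\ \text{ if }x_1>0. \tag{2}$$

Let $D(z)=\operatorname{dist}(z,\omega)$ and $\Gamma(z)=(2+D(z))^{d+2}$. The *range* of a path is the set of unit lattice cubes it visits; we use the same word for its size.

**Lemma 1.**

(a) The $\mathbb P$-expected weight of Brownian motion stopped when its range reaches $k$ is at most $Ce^{-ck}$.

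(b) There is $s_0>0$ such that $E_x[\mathrm{wt}\cdot e^{s_0A}]\le C$ for the path up to any stopping time, and $\int_{B(z)}g^{s_0}(x,y)\,dy\le C\Gamma(z)$.

(c) If $|s|\le s_0$ and $|x-y|\ge2$, then $c\,e^s(x,y)\le g^s(x,y)\le C\Gamma(y)e^s(x,y)$.

*Proof.* (a) Mark the starting point, and then each first point at distance $3r_0+3$ from all earlier marks. There are at least $ck$ marks. Keep only the portions from each mark to the exit from its unit ball. For a fixed path, these see independent potentials. Their averaged weights are i.i.d. functions of the Brownian increments, with mean less than one.

(b) Kill the motion at rate $\lambda+V$. From a point where $U>0$ it is killed within unit time with probability at least $c$. So the value of $A$ at the killing time has uniformly exponential tails.

From $B(z)$ the motion is killed within time $(2+D(z))^2$ with probability at least $c(2+D(z))^{-d}$. So its total time in $B(z)$ has $L^2$ norm at most $C\Gamma(z)$. Now apply Cauchy–Schwarz.

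(c) By Harnack, $g^s(x,y)$ is comparable to $\int_{B(y)}g^s(x,z)dz$. Apply the Markov property at $H(y)$ and use (b). ∎

Harnack's inequality and the Markov property now give three bounds.

**Skeleton bound.** Let $|x-y|\ge2$. In $e(x,y)$ or $\mu_{x,y}$, the paths visiting $B(z_1),\dots,B(z_{k-1})$ in order have mass at most
$$C^k\Gamma(y)\exp\Big(-\sum_{i<k}a(z_i,z_{i+1})\Big),\qquad z_0=x,\ z_k=y. \tag{3}$$
(Final points within distance $4$ of $y$ can simply be discarded.)

**Hitting bound.** If $|y-z|\ge3$, then
$$\mu^s_{x,y}(\text{visit }B(z))\asymp e^s(x,z)\,g^s(z,y). \tag{4}$$

**Occupation bound.** If $S\ni z$ has bounded diameter, then
$$E_{Q_y}[\text{time in }S]\le C\min(\Gamma(z),1/\lambda)\,Q_y(\text{visit }S). \tag{5}$$

**Localisation.** By Lemma 1(a), for each $C'$ there is $C_1$ such that the following event has probability at least $1-Ce^{-cr}$:

> $B(z,r)$ contains a Poisson point, and from every point of $B(z,r)$ the weight of reaching $\partial B(z,C_1r)$ is at most $e^{-C'r}$.

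Fix $C'$ large. On this event, for $x,y\in B(z,r)$, paths leaving $B(z,C_1r)$ carry at most a fraction $e^{-r}$ of $e(x,y)$ and of $\mu_{x,y}$.

To *localise* a property of these masses, we state it for paths confined to $B(z,C_1r)$, relax its inequalities by a factor $2$, and intersect with the event above. The localised property is determined by $\omega\cap B(z,C_1r+r_0)$. It loses only $o(1)$ in probability as $r\to\infty$, and it implies the original property up to bounded factors in the masses. Such factors never matter, and we suppress them.

Next is a Peierls estimate. Let $1\le w\le r$. Tile each hyperplane $\Pi_j=\{x_1=jr\}$ by *cells*, which are cubes of side $w$. For a path from $0$, let $z_j$ be its first point on $\Pi_j$ and $S_j$ the cell containing $z_j$. Put
$$\Delta_j=\big(|(z_{j+1}-z_j)_\perp|\wedge r\big)/w.$$

**Lemma 2.** For each cell $S\subset\Pi_j$ let $\xi(S)\ge0$ be determined by $\omega$ within distance $Lr$ of $\Pi_j$, with $\mathbb Ee^{\xi(S)}\le2$. With probability at least $1-e^{-u}$, every path from $0$ to $\Pi_k$ of range at most $Lkr$ satisfies
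$$\sum_{j<k}\xi(S_j)\le C_L\Big(u+\sum_{j<k}\log(2+\Delta_j)\Big).$$

*Proof.* We may compute $\Delta_j$ from the centres of the cells. The cubes of the grid of mesh $r$ met by the path form a connected set of at most $Ck$ cubes. There are at most $e^{Ck}$ such sets. Fix one, and suppose that $n_j$ of its cubes meet $\Pi_j$.

Given $S_j$, the sum of $(2+\Delta_j)^{-d}$ over the possible $S_{j+1}$ is at most $C(1+n_{j+1})$. Also $\prod_j(1+n_j)\le e^{Ck}$. So the sum of $\prod_j(2+\Delta_j)^{-d}$ over all possible sequences of cells is at most $e^{Ck}$.

For a fixed sequence, Hölder's inequality over residue classes of $j$ gives $\mathbb E\exp(c_L\sum\xi(S_j))\le2^k$. Markov's inequality and a union bound finish the proof. ∎

We repeatedly combine this lemma with the following observation. Suppose that the total weight from $z\in\Pi_j$ to $\Pi_{j+1}$, including any extra factor assigned to that portion of the path, is at most $\kappa(z)$. Then the Markov property gives
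$$E_0\Big[(\text{weight up to }\Pi_k,\text{ with the extra factors})\prod_{j<k}\kappa(z_j)^{-1}\Big]\le1. \tag{6}$$

**Proposition 3.** Let $N(r)=\|X(0,re_1)\|$. Then $N(r)\le Cr^{1-c}$ for $r\ge1$. If $d=2$, then (P) holds.

*Proof.* Let $\nabla_z$ denote the increment on adding a point at $z$.

*Concentration.* We use Wu's inequality [Wu, Proposition 3.1]: if $\nabla_zF\le p$ and $\nu\int(\nabla_zF)^2dz\le q$, then
$$\mathbb P(F-\mathbb EF>u)\le\exp\Big(-\frac u{2p}\log\Big(1+\frac{pu}q\Big)\Big).$$

Let $\eta=r^{-1/8}$ and $F=-\log e_{\lambda+\eta}(0,re_1)$. By Jensen and (5), $0\le\nabla_zF\le C/\eta$. Under $Q^{\lambda+\eta}_{re_1}$ we have $Ee^{\eta H}\le e^{Cr}$, so $\int\nabla_zF\,dz\le C\,EH\le Cr/\eta$. Applying Wu's inequality to $\pm F$ gives
$$\mathbb P(|F-\mathbb EF|>r^{3/4})\le2e^{-cr^{1/4}}.$$

By Jensen, $0\le F+\log e_\lambda(0,re_1)\le\eta E_{Q^\lambda_{re_1}}H$. Outside an event of probability $Ce^{-r^c}$, we have $\Gamma(z)\le(r+|z|)^{1/20}$ for all $z$, and $Q^\lambda_{re_1}(\text{range}\ge k)\le e^{-ck}$ for all $k\ge Cr$. Then (5) gives $E_{Q^\lambda_{re_1}}H\le Cr^{21/20}$. Since $0\le a(0,re_1)\le Cr$, we conclude that
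$$\|a(0,re_1)-f(r)\|\le Cr^{1-c},\qquad f(r):=\mathbb Ea(0,re_1).$$

*The mean.* Subadditivity gives $f(r)\ge\alpha r$. Take $w=r$, and let $\kappa(z)$ be the weight of reaching $\partial B(z,r)$ from $z$. By concentration and a union bound, $\sup_S\log\kappa\le-f(r)+Cr^{1-c}\xi(S)$ with $\xi$ as in Lemma 2 and a smaller $c$.

Apply (6), Lemma 2 with $u=k$, and Lemma 1(a). With probability tending to one as $k\to\infty$, the weight of reaching $\Pi_k$ is at most $2\exp(-kf(r)+Ckr^{1-c})$. The shape theorem gives $f(r)\le\alpha r+Cr^{1-c}$.

*Lower bound for $d=2$.* Suppose $N(r)\le Cr^{1/10}$ for all $r\ge1$. Let $F=-\log e(0,ne_1)$ and $Q=Q_{ne_1}$. A point $z$ at distance $n^{3/5}$ from the segment $[0,ne_1]$ has $|z|+|ne_1-z|\ge n+cn^{1/5}$. By (3), the path stays in the tube of this radius with $\mathbb EQ$-probability tending to one.

Let $z$ be at distance at least $10r_0$ from both endpoints, and put $p_z=Q(\text{visit }B(z,3r_0))$. Deleting the Poisson points in $B(z,2r_0)$ can only increase $p_z$. If that ball is empty, then $\nabla_zF\ge cp_z$ by the Markov property and Harnack. Hence $\mathbb E\nabla_zF\ge c\,\mathbb Ep_z$.

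The integral of $\mathbb Ep_z$ over the tube is at least $cn$. The first term of the chaos expansion and Cauchy–Schwarz give
$$\operatorname{Var}F\ge\nu\int(\mathbb E\nabla_zF)^2dz\ge cn^2/n^{8/5}=cn^{2/5}.$$
This contradicts $\operatorname{Var}F\le Cn^{1/5}$. ∎

## 3. Good scales

From now on assume (P). Fix $\beta\in(0,1/2)$ such that $N(r)r^{-\beta}$ is unbounded and $N(r)r^{\beta-1}\to0$.

Choose a large $\ell_1$ that maximises $N(r)r^{-\beta}$ on $[1,\ell_1]$ up to a factor $2$. Then choose $\ell\ge\ell_1$ that maximises $N(r)r^{\beta-1}$ on $[\ell_1,\infty)$ up to a factor $2$. This gives a sequence $\ell\to\infty$ such that, with $t=N(\ell)$,
$$N(r)\le4t_r\quad(r\ge1),\qquad t_r:=t\max\{(r/\ell)^\beta,(r/\ell)^{1-\beta}\},$$
and $c\ell^\beta\le t\le C\ell^{1-\beta}$. Put $w_r=\sqrt{rt_r}$.

Below, $\ell$ belongs to this sequence, $r/\ell$ lies in a compact subset of $(0,\infty)$, and $\ell$ is large depending on that subset. Thus $\log r\ll t_r\ll w_r\ll r$. The constants in the next two lemmas do not depend on the subset. An *$L$-box* is a translate of $[0,Lr]\times[0,Lw_r]^{d-1}$.

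**Lemma 4.**

(a) Let $\mathcal A,\mathcal A'$ lie in one $L$-box, with $y_1-x_1\ge r/L$ for all $x\in\mathcal A$, $y\in\mathcal A'$. Then $\|\sup_{\mathcal A\times\mathcal A'}T_+\|\le C_Lt_r$.

(b) For an $L$-box $\mathcal A$,
$$\Big\|\sup\big(-T(x,y)+c_L|(y-x)_\perp|^2/r\big)_+\Big\|\le C_Lt_r,$$
where the supremum is over $|x-y|\le Lr$ with $x$ or $y$ in $\mathcal A$.

*Proof.* (a) Take a point $p$ of the box longitudinally midway between the two sets. We bound $T(p,y)$; the bound on $T(x,p)$ is symmetric.

Let $y^k$ be the point nearest to $y-2^{-k}\frac r{4L}e_1$ in the lattice $2^{-k}\big(\frac r{16L}\mathbb Z\times w_r\mathbb Z^{d-1}\big)$. Join $p$ to $y$ through $y^0,y^1,\dots$, stopping when $2^{-k}r\le1$.

The $k$-th step has first coordinate of order $2^{-k}r$ and transverse length $O(2^{-k}w_r)$. By (2), its $b$-value is at most $C2^{-k}t_r$. There are at most $C2^{dk}$ possible $k$-th steps, so the maximum of $|X|$ over them has norm at most $C(k+1)2^{-\beta k}t_r$. Sum over $k$.

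(b) Say $x\in\mathcal A$. Cover the possible $y$ by boxes $\mathcal A_i$ of length $3Lr$ and transverse side $w_r$, at transverse offsets $iw_r$, $i\in\mathbb Z^{d-1}$. Take $p$ at distance $r$ to the left of $\mathcal A$, and $p_i$ at distance $r$ to the right of $\mathcal A_i$. For $y\in\mathcal A_i$,
$$-T(x,y)\le-X(p,p_i)-b(p_i-p)+T(p,x)+T(y,p_i). \tag{7}$$
By (2), $b(p_i-p)\ge(c|i|^2-C)t_r$. By (a), the other terms are bounded above by a variable of norm at most $Ct_r$. Take a union bound over $i$. ∎

**Lemma 5.** Use cells of side $w_r$. With probability at least $1-e^{-u}$, the path stopped at $\Pi_k$ satisfies
$$E_0\Big[\mathrm{wt}\cdot\exp\Big(\alpha kr+ct_r\sum_{j<k}\Delta_j^2\Big);\ \text{range}\le Lkr\Big]\le e^{C_Lt_r(k+u)}. \tag{8}$$
Consequently
$$\mathbb Ee^{-\vartheta X(0,x)}\le e^{C|x|/r}\qquad\text{for }|x|\ge3r,\quad0\le\vartheta\le c/t_r. \tag{9}$$

*Proof.* Give the portion from $z_j$ to $z_{j+1}$ the extra factor $\exp(\alpha r+2ct_r\Delta_j^2)$. We bound its total weight by a sum $\kappa$ of two local terms.

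- The first is the contribution of paths confined to the localisation ball. It is controlled by Lemma 4(b), after summing over $r^C$ endpoints.
- The second is $e^{(\alpha+2c)r}$ times the weight of leaving that ball. It is controlled by Lemma 1(a).

Thus $\sup_S\log\kappa\le Ct_r\xi(S)$ with $\xi$ as in Lemma 2. Now (8) follows from (6), Lemma 2, and the inequality $C\log(2+\Delta)\le c\Delta^2+C'$.

For (9), change $r$ by a bounded factor so that $|x|-1=kr$. Integrate (8) over $u$, and use Lemma 1(a) for paths of large range. ∎

It follows that, for all $\theta,L>0$,
$$\limsup_{\ell}\sup_{|x|\le L\ell}\mathbb Ee^{\theta|X(0,x)|/t}<\infty. \tag{10}$$
To see this, take $r=\delta\ell$ with $\delta$ so small that $\theta t_r/t$ is small. For $|x|\le3r$ the claim is immediate. Otherwise (9) bounds the lower tail. For the upper tail, split $[0,x]$ into segments of length at most $r$, and confine the paths for each segment to its localisation ball. This changes the norms by $O(1)$ and gives variables with bounded range of dependence. The triangle and Hölder inequalities complete the argument.

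## 4. Cheap crossings exist

Pass to a subsequence along which $X(0,K\ell e_1)/t$ converges in law to some $X_K$, for every integer $K\ge1$. By (10), all exponential moments converge. By the triangle inequality and FKG, $Ee^{-\theta X_K}$ is supermultiplicative in $K$. Define
$$\psi(\theta)=\lim_K\frac1K\log Ee^{-\theta X_K}=\sup_K\frac1K\log Ee^{-\theta X_K},\qquad\theta\ge0.$$

This function is convex. It is nonnegative because $EX_K\le CK^{1-\beta}$. It is finite by (9) with $r/\ell$ small. By (9) with $r/\ell$ large, $\psi(\theta)=o(\theta)$ as $\theta\to0$.

Concatenating many copies of a segment and one remainder of length at most $\ell$, and using FKG, also gives
$$\limsup_\ell\sup_{|x|\le L\ell}\mathbb Ee^{-\theta X(0,x)/t}\le e^{L\psi(\theta)}. \tag{11}$$

**Proposition 6.** There is $\theta>0$ with $\gamma:=\psi(2\theta)-2\psi(\theta)>0$.

*Proof.* Otherwise $\psi\equiv0$, since $\psi(\theta)=o(\theta)$. By (11), the negative part of $X(0,x)/t$ then tends to zero in probability whenever $|x|=O(\ell)$. Write $w=w_\ell$.

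*Step 1: barriers.* We have $X_1\ge0$, and $Ee^{X_1}=2$ by the definition of $t$. Hence $P(X_1>2c_1)>2c_1$ for some $c_1>0$.

For small $\varepsilon$ consider the hyperplanes $x_1=j\ell'$, where $\ell'=(1-2\varepsilon)\ell$. For $\zeta\in\varepsilon w\mathbb Z^{d-1}$, call $(j,\zeta)$ a *barrier* if $T(z,z')\ge c_1t$ whenever $z,z'$ lie on hyperplanes $j,j+1$ and have transverse coordinates within $\varepsilon w$ of $\zeta$ in the sup norm.

Apply (7) with the points $(j\ell'-\varepsilon\ell,\zeta)$ and $((j+1)\ell'+\varepsilon\ell,\zeta)$, which are exactly $\ell$ apart. By Lemma 4(a) with $r=\varepsilon\ell$, the two connection costs have norm $O(\varepsilon^\beta t)$. So we can fix $\varepsilon$ such that each localised barrier event has probability at least $c_1$ for large $\ell$.

*Step 2: an almost straight chain.* Fix a large $K$. We claim that, for large $\ell$, with probability at least $1/2$ there are points $z_0=0,z_1,\dots,z_K=K\ell'e_1$ on successive hyperplanes such that
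$$\sum_jT(z_j,z_{j+1})\le CK^{1-\beta}t,\qquad T(z_j,z_{j+1})\ge\frac{c|(z_{j+1}-z_j)_\perp|^2}{\ell}-\frac tK. \tag{12}$$
Here $c$ and $C$ do not depend on $K$.

Localisation and (3) give a chain in $B(0,CK\ell)$ whose total cost is at most $X(0,z_K)+O(K\log\ell)$. Markov's inequality gives the first bound with probability at least $0.9$.

That bound also applies to $T(0,z_j)+T(z_j,z_K)$. By Lemma 4(b) at scale $K\ell$, outside an event of probability $0.1$, all $z_j$ are then within $L_Kw$ of the axis, for some constant $L_K$.

Cover this part of each hyperplane by cubes of side $\delta w$. Apply (7) to each pair of cubes on consecutive hyperplanes, with auxiliary points at distance $\delta\ell$. The largest connection cost has norm at most $C\delta^\beta\log(KL_K/\delta)\,t$. The finitely many $X$-terms are at least $-o(t)$ in probability. Taking $\delta$ small and using (2) gives the second bound in (12).

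*Step 3: the chain cannot avoid the barriers.* By (12) and Cauchy–Schwarz,
$$\sum_j|(z_{j+1}-z_j)_\perp|\le CK^{1-\beta/2}w.$$
Set $\zeta_0=0$. Keep $\zeta_j=\zeta_{j-1}$ if $(z_j)_\perp$ is within $\varepsilon w$ of it, and otherwise let $\zeta_j$ be the nearest grid point. In the sup norm, the total variation of $\zeta$ is at most three times that of $z_\perp$. So $\zeta$ changes $o(K)$ times and belongs to a deterministic family of $e^{o(K)}$ sequences.

Localised barriers have bounded range of dependence in $j$. With probability at least $1-e^{-cK+o(K)}$, every sequence in this family has at least $cK$ barriers $(j,\zeta_j)$. Each barrier with $\zeta_{j+1}=\zeta_j$ costs at least $c_1t/2$, and every other step costs at least $-t/K$. The total cost is therefore at least $c'Kt$. For large $K$ this contradicts (12). ∎

## 5. Highways

We first prove a BK inequality for fractional moments.

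**Lemma 7.** Let $\mathfrak m$ be a finite deterministic measure on paths in a bounded set. Put
$$\mathcal Z=\int\mathrm{wt}\,d\mathfrak m,\qquad\mathcal Y=\iint\mathbf 1\{\operatorname{dist}(\pi,\pi')>2r_0\}\,\mathrm{wt}(\pi)\,\mathrm{wt}(\pi')\,\mathfrak m(d\pi)\,\mathfrak m(d\pi').$$
Then $\mathbb E\mathcal Y^\vartheta\le(\mathbb E\mathcal Z^\vartheta)^2$ for $0<\vartheta\le1$.

*Proof.* Evaluate the two weights in two Poisson processes of intensity $\nu$ that share a component of intensity $v\nu$ and are otherwise independent.

Suppose that adding $z$ to the first process decreases $\mathcal Y$ by $\delta_1$, and that adding it to the second decreases $\mathcal Y$ by $\delta_2$. No contributing pair has both paths within $r_0$ of $z$. So adding $z$ to both decreases $\mathcal Y$ by exactly $\delta_1+\delta_2$. By the perturbation formula and concavity,
$$\frac d{dv}\mathbb E\mathcal Y^\vartheta=\nu\int\mathbb E\big[(\mathcal Y-\delta_1-\delta_2)^\vartheta-(\mathcal Y-\delta_1)^\vartheta-(\mathcal Y-\delta_2)^\vartheta+\mathcal Y^\vartheta\big]dz\le0.$$
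At $v=0$, $\mathcal Y$ is at most a product of two independent copies of $\mathcal Z$. ∎

Fix $\theta$ and $\gamma$ from Proposition 6. Let $K$ be a large multiple of $10$, and put
$$r=\lceil K^{1+\beta}\rceil\ell,\qquad\Theta=\frac{\gamma Kt}{200\,\theta}.$$
The reason for this choice of $r$ is that
$$t_r\le2K^{1-\beta^2}t,\qquad w_r^2/(K\ell)\ge K^{1+\beta/2}t. \tag{13}$$
In this section $\ell\to\infty$ first and $K\to\infty$ second. Moment bounds and the phrase "with high probability" refer to this order.

Define cylinders and a slab by
$$\mathcal C_i=\{-i\ell\le x_1\le(K+i)\ell,\ |x_\perp|\le iw_r\},\qquad\Sigma=\{K\ell/2\le x_1\le(K/2+1)\ell\}.$$
*Level $j$* is the hyperplane $x_1=j\ell$. The *normalised mass* of a set of paths from $x$ to $y$ is its mass times $e^{\alpha(y_1-x_1)}$. In particular $\hat g(x,y)=e^{\alpha(y_1-x_1)}g(x,y)$.

Put $x^0=0$ and $y^0=K\ell e_1$. Let $e^G$ be the normalised $\mu_{x^0,y^0}$-mass of the paths staying in $\mathcal C_1$, and let $Q^{\rm conf}$ be the polymer conditioned to stay there. Define
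$$d\mathbb P^*=\frac{e^{2\theta G/t}}{\mathbb Ee^{2\theta G/t}}\,d\mathbb P.$$
The density decreases with $\omega$ and depends only on $\omega\cap\mathcal C_2$.

A path is *regular* if it stays at transverse distance less than $w_r$ from its starting point, and its first coordinate never drops by $\ell/2$. A regular path with endpoints in $\mathcal C_4$ stays in $\mathcal C_5$.

**Proposition 8.** There is $c_0>0$ such that the following holds with high $\mathbb P^*$-probability.

1. $G\ge4\Theta$.
2. Let $x,y\in\mathcal C_4$ satisfy $|x-y|\ge2$ and $\hat g(x,y)\ge e^{G-\Theta}$. Then $x_1<K\ell/10$ and $y_1>9K\ell/10$.
3. Let $\mathcal E$ be a path event determined by the portion between the first and last visits to $\Sigma$, with $Q^{\rm conf}(\mathcal E)\ge1/2$. Then $Q_{x,y}(\mathcal E,\text{ regular})\ge c_0$ for all $x,y$ as in 2.

*Proof. Step 1: moments.* For $I=[i,j]\subset[-6,K+6]$ with $|I|\ge1$, let
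$$G_I=C\log\big(\ell\sup_{\mathcal C_6}\Gamma\big)+\sup\Big(-T(x,y)+\frac{c|(y-x)_\perp|^2}{K\ell}\Big).$$
The second supremum is over $x,y\in\mathcal C_6$ with $x_1\ge i\ell$ and $y_1\le j\ell$. The first term has norm $O(\log\ell)=o(t)$; it absorbs the factors from (3) and from sums over endpoints. Note that $G_I\ge0$. Write $G_*=G_{[-6,K+6]}$.

For each fixed $\vartheta>0$ we claim that
$$\mathbb Ee^{\vartheta G_I/t}\le e^{|I|\psi(\vartheta)+o(K)}. \tag{14}$$
Pairs with $y_1\le x_1-\ell$ do not contribute, since they have $-T\le-\alpha\ell$. For the other pairs, cover $\mathcal C_6$ by $C_\delta K^C$ boxes of length $\delta\ell$ and transverse side $\delta w_\ell$, and apply (7) to each pair of boxes.

Fix $p>1$ with conjugate exponent $p'$. By Lemma 4(a), for $\delta$ small the connection costs have bounded exponential moments of order $p'\vartheta/t$. Hölder's inequality, (2) and (11) bound the left side of (14) by $C_pK^C\exp((|I|+1)\psi(p\vartheta)/p)$. Since $\psi$ is continuous, (14) follows.

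For $x,y\in\mathcal C_4$ with $|x-y|\ge2$, the irregular paths have normalised mass at most
$$\exp(2G_*-cK^{1+\beta/2}t). \tag{15}$$
To see this, stop the path when it first becomes irregular or leaves $\mathcal C_5$, and apply (3). A transverse displacement $w_r$ costs $cw_r^2/(K\ell)$, which is bounded below by (13). In the other cases the path backtracks by $\ell/2$ between two points of $\mathcal C_5$. This costs $\alpha\ell/2$, because $a\ge0$.

Regular paths from $x^0$ to $y^0$ stay in $\mathcal C_1$. So $\hat g(x^0,y^0)$ exceeds $e^G$ by at most (15). Since $G\le G_*$, the definition of $\psi$ and (14) give
$$\mathbb Ee^{\vartheta G/t}=e^{K\psi(\vartheta)+o(K)}. \tag{16}$$
In particular, for fixed $K$, the density $d\mathbb P^*/d\mathbb P$ is bounded in $L^2$ as $\ell\to\infty$.

*Step 2: disjoint pairs.* Put $k_1=K/5$ and $k_2=2K/5$. Consider pairs of regular paths whose portions between their first hits of levels $k_1$ and $k_2$ are at distance more than $2r_0$. Let $Y$ be the supremum of their normalised $\mu_{x,y}\otimes\mu_{x',y'}$-mass, over endpoints in $\mathcal C_4$ with $x_1,x'_1\le K\ell/10$ and $y_1,y'_1\ge9K\ell/10$. We claim that
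$$\mathbb EY^{\theta/t}\le\exp\big(K\psi(2\theta)-\gamma K/5+o(K)\big). \tag{17}$$

Cut each path at its first hits of levels $k_1-2$, $k_1$, $k_2$ and $k_2+2$. Each of the five portions stays in $\mathcal C_5$ and backtracks by less than $\ell/2$. For $i\ne3$, let $Y_i$ be the supremum of the normalised mass of the $i$-th portion under these restrictions.

In the third portion, discard the path up to its exit from $B(\zeta,2)$, where $\zeta$ is a nearby point in a $1$-net of level $k_1$. The exit law has bounded density with respect to the uniform law. Let $\mathfrak m$ be the sum over the net of the laws of Brownian motion started uniformly on $\partial B(\zeta,2)$ and stopped at level $k_2$. Restrict it to paths in $\mathcal C_5\cap\{x_1\ge(k_1-1)\ell\}$, and multiply it by $e^{\alpha(k_2-k_1)\ell}$.

With $\mathcal Y$ and $\mathcal Z$ as in Lemma 7, we get
$$Y\le C\,Y_1^2\,Y_2^2\,\mathcal Y\,Y_4^2\,Y_5^2.$$
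The variables $Y_1$, $\mathcal Y$, $Y_5$ are independent. Each of $Y_1,Y_2,\mathcal Z,Y_4,Y_5$ is at most $e^{G_I}$, with respective lengths $|I|$ equal to $K/5,\,0,\,K/5,\,0,\,3K/5$ up to $O(1)$.

Use Hölder's inequality with an exponent close to $1$ on $Y_1^2\mathcal YY_5^2$. The factors $Y_2,Y_4$ contribute $e^{o(K)}$. By (14) and Lemma 7, the rest contributes at most $\exp(\frac{4K}5\psi(2\theta)+\frac{2K}5\psi(\theta)+o(K))$. This is (17).

*Step 3: typical behaviour under $\mathbb P^*$.* With high $\mathbb P^*$-probability:

(i) $G_I\le G-4\Theta$ for $I=[K/10,K+6]$ and for $I=[-6,9K/10]$;

(ii) $G_*\le G+\Theta$;

(iii) $G_*\le K^{1+\beta/4}t$;

(iv) $Y\le e^{2G-7\Theta}$.

Indeed, the failure of (i), (ii) or (iv) gives an upper bound on the density $e^{2\theta G/t}$. By (14), (16) and (17), their failure probabilities are at most, respectively, $e^{o(K)}$ times
$$e^{\gamma K/25-K\psi(2\theta)/10},\qquad e^{-\gamma K/100},\qquad e^{7\gamma K/200-\gamma K/5}.$$
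All three are exponentially small, since $\psi(2\theta)\ge\gamma$. Statement (iii) follows from $G\le G_*$ and (14) with $\vartheta=2\theta+1$.

Call $(x,y)\in\mathcal C_4^2$ *heavy* if $|x-y|\ge2$ and $\hat g(x,y)\ge e^{G-3\Theta}$. By (i), $G\ge4\Theta$, and heavy pairs have $x_1<K\ell/10$ and $y_1>9K\ell/10$. This proves assertions 1 and 2.

By (iii) and (15), the polymer of a heavy pair is regular with probability $1-o(1)$. Then (iv) gives:

> (M) Independent polymers for any two heavy pairs come within distance $2r_0$ of each other between their first hits of levels $k_1$ and $k_2$, with probability $1-o(1)$.

Reflection in level $K/2$, combined with time reversal, preserves $\mathbb P^*$. So we may assume that the mirror statement holds for the reversed polymers.

*Step 4: changing the endpoints.* Let $\hat g(x,y)\ge e^{G-\Theta}$. Apply (M) to $(x,y)$ and $(x^0,y^0)$. Summing over meeting places and using (4), we obtain
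$$\hat g(x^0,y)\,\hat g(x,y^0)\ge\ell^{-C}\hat g(x,y)\,\hat g(x^0,y^0).$$
By (ii), $\hat g(x,y^0)\le e^{G+\Theta}$. Hence $(x^0,y)$ is heavy too.

Put $q(u,v)=Q_{u,v}(\mathcal E)$. Under $Q_{x,y}$, the function $q(\cdot,y)$ evaluated along the path is a martingale until the path enters $\Sigma$. By Doob's inequality, it stays below $\sqrt{q(x,y)}$ with probability at least $1-\sqrt{q(x,y)}$.

By (M) and Harnack, the polymer $Q_{x^0,y}$ therefore enters the set $\{q(\cdot,y)\le C\sqrt{q(x,y)}\}$ before $\Sigma$ with probability at least $1-\sqrt{q(x,y)}-o(1)$. Optional stopping gives the first inequality below. The same argument for the reversed polymers gives the second:
$$q(x^0,y)\le C\sqrt{q(x,y)}+o(1),\qquad q(x^0,y^0)\le C\sqrt{q(x^0,y)}+o(1).$$
Finally, $q(x^0,y^0)\ge Q^{\rm conf}(\mathcal E)-o(1)\ge1/2-o(1)$. So $q(x,y)$ is bounded below by a positive constant, which proves assertion 3. ∎

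## 6. There is only one phase

For real $n$ let $\mu_n=\int_{B(ne_1)}\mu_{0,y}\,dy$. Call a family of events $\mathcal E_n$, depending on the path and the environment, *negligible* if for some $c>0$ and all large $n$,
$$\mathbb P\big(\mu_n(\mathcal E_n)\ge e^{-(\alpha+c)n}\big)\le e^{-cn}.$$
Finite unions of negligible families are negligible. So are events about the environment that have exponentially small probability. By Lemma 1, so are $\{\text{range}\ge C_0n\}$ and $\{A\ge C_0n\}$ for a suitable $C_0$.

For every $\delta>0$, (9) gives
$$\mathbb P\big(|\mu_n|\ge e^{-(\alpha-\delta)n}\big)\le e^{-c_\delta n}\quad\text{for large }n. \tag{18}$$

Define
$$m_-=\sup\{m:\{A\le mn\}\text{ is negligible}\},\qquad m_+=\inf\{m:\{A\ge mn\}\text{ is negligible}\}.$$
The whole space is not negligible, so $0\le m_-\le m_+<\infty$.

**Proposition 9.** $m_-=m_+$.

Suppose instead that $m_-<m_+$, and let $\bar m$ be their midpoint. We first show that each extreme phase is homogeneous at scale $\ell$. We then construct a measure that selects it.

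Cut a path at the successive times when it reaches an integer level different from the last one visited. Call the resulting portions *steps*. For a sign $\pm$, a step is *wrong* if $\pm(A(\text{step})-\bar m\ell)\le0$. An *$\ell$-cube* is a cube of the grid of mesh $\ell$.

**Lemma 10.** For each $\varepsilon>0$ one can define *good* $\ell$-cubes, determined by $\omega$ within distance $C\ell$ of the cube, such that a cube is good with probability tending to one as $\ell\to\infty$, and the following holds for large $\ell$. Outside a negligible event, a path with $\pm(A-m_\pm n)\ge-\varepsilon n$ has at most $C\varepsilon n/\ell$ wrong steps starting in good cubes. The constant $C$ does not depend on $\varepsilon$ or $\ell$.

*Proof.* Let $J=[(m_--\varepsilon)\ell,(m_++\varepsilon)\ell]$. A cube is good if the localised versions of the following hold at all its points $z$:

(a) the weight of reaching $\partial B(z,\ell)$ is at most $e^{-(\alpha-\delta)\ell}$;

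(b) the weight of reaching $\{x_1=z_1+\ell\}$ with $A\notin J$ is at most $e^{-(\alpha+c_\varepsilon)\ell}$.

For any fixed $\delta>0$, (a) has probability tending to one by Proposition 3.

For (b), take $\varepsilon'\ll\varepsilon$. Proposition 3 handles paths ending at distance more than $(1+\varepsilon')\ell$ from $z$. For the other paths, move both endpoints to lattice points by modifying the path for a bounded time at each end. This changes $A$ by $O(1)$ and masses by bounded factors; paths of duration less than one have mass at most $Ce^{-c\ell^2}$. Isotropy, the definition of $m_\pm$ and a union bound show that (b) has probability tending to one, for a suitable $c_\varepsilon>0$.

By Hölder and Lemma 1(b), there is $s_1=s_1(\varepsilon)\in(0,s_0)$ such that the path from $z$ to the next level to its right satisfies
$$\kappa(z):=E_z\big[\mathrm{wt}\cdot e^{s_1\operatorname{dist}(A,J)}\big]\le2e^{-(\alpha-\delta)\ell}$$
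when $z$ is in a good cube. Everywhere, $\kappa\le e^{C\ell}$. Choose $\delta\ll s_1\varepsilon$.

A path of range at most $C_0n$ meets a connected set of at most $Cn/\ell$ $\ell$-cubes. Take a union bound over such sets and their subsets. For large $\ell$, outside a negligible event, the path meets at most $\delta n/\ell$ bad cubes.

Let $k=\lfloor(n-1)/\ell\rfloor$. For $j<k$, let $A_j$ be the value of $A$ between the first hits of levels $j$ and $j+1$. Let $A_k$ be the value on the remaining portion. By (6) and Lemma 1(b), among paths meeting so few bad cubes, those with
$$\sum_{j<k}\operatorname{dist}(A_j,J)+A_k>\varepsilon n$$
have mass at most $C\Gamma(ne_1)\,2^k\exp(-\alpha k\ell+C\delta n-s_1\varepsilon n)$. This event is therefore negligible.

Off this event, $\pm(A-m_\pm n)\ge-\varepsilon n$ implies $\sum_{j<k}|A_j-m_\pm\ell|\le C\varepsilon n$. So at most $C\varepsilon k$ of the $A_j$ lie on the wrong side of $\bar m\ell$.

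By (a) and the Markov property, it is also negligible to make more than $(1+\varepsilon)k$ steps from good cubes. At least $(1-C\delta)k$ of the levels $0,\dots,k-1$ are visited only in good cubes, and a step starts from each of them. Hence all but $C\varepsilon k$ of the steps from good cubes are the only step from some level $j\in[0,k)$. Such a step is exactly the portion defining $A_j$. The lemma follows. ∎

For a sign $\pm$, take $s$ with $0<\pm s<s_0$, and $\rho\in(0,1)$. Put $\mathcal Z_n=|\mu_n^s|$, and define a probability measure on environments and paths by
$$\mathbf P_n(d\omega,d\pi)=\frac{\mathcal Z_n^{\rho-1}\,\mu_n^s(d\pi)\,\mathbb P(d\omega)}{\mathbb E\mathcal Z_n^\rho}.$$

**Lemma 11.** For each sign there is a sequence $n\to\infty$ with the following property. Let $\mathcal E_n$ be negligible and $\varepsilon>0$. If $|s|$ is small enough, and then $\rho$ is small enough, both $\mathcal E_n$ and $\{\pm(A-m_\pm n)<-\varepsilon n\}$ have exponentially small $\mathbf P_n$-probability along the sequence.

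*Proof.* Write $\Xi(\mathcal E)=e^{(\alpha-sm_\pm)n}\mu_n^s(\mathcal E)$, and let $\Xi$ be its value on the whole space. Then $\mathbf P_n(\mathcal E)\le\mathbb E\,\Xi(\mathcal E)^\rho/\mathbb E\,\Xi^\rho$.

For each $i\ge1$, the family $\{\pm(A-m_\pm n)\ge-n/i\}$ is not negligible. A diagonal choice gives a sequence along which $\mathbb E\,\Xi^\rho\ge e^{-o(n)}$ for all fixed $s$ and $\rho$.

By Hölder and Lemma 1(b),
$$\Xi(\mathcal E_n)\le\big(e^{\alpha n}\mu_n(\mathcal E_n)\big)^{1-|s|/s_0}\big(e^{Cn}\Gamma(ne_1)\big)^{|s|/s_0}.$$
For small $|s|$ this is exponentially small, outside an event of exponentially small probability. The same is true for the second event, by (18), since its $\Xi$-mass is at most $e^{(\alpha-|s|\varepsilon)n}|\mu_n|$.

On the exceptional events use $\Xi\le e^{Cn}\Gamma(ne_1)$ and take $\rho$ small. ∎

### Proof of Proposition 9

Use hyperplanes $\Pi_j$ of spacing $r=\lceil K^{1+\beta}\rceil\ell$ and cells of side $w_r$. Let $k=\lfloor(n-1)/r\rfloor$. The parameters are chosen in the order
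$$L,\ p,\ \Lambda,\ K,\ \varepsilon,\ \ell,\ \text{the sign},\ s,\ \rho,\ n.$$

**Step 1: favourable cells.** By (8) with $u=k$, the event $\{\sum\Delta_j^2>C_2k\}$ is negligible for some $C_2$ independent of $K$ and $\ell$.

Say that a path *uses* a cell $S\subset\Pi_j$, where $3\le j\le k-3$, if $z_j\in S$ and $\Delta_{j-1},\Delta_j\le L$. Fix $L$ so that, outside a negligible event, at least $0.9k$ cells are used.

Translate the centre of $S$ to the origin and adopt the notation of Section 5. Let
$$\mathcal O=B(0,2r),\qquad\mathcal D_\pm=\{x_1=\pm r,\ |x_\perp|\le(L+d)w_r\}.$$
Consider two properties of an environment.

**(O)** The set $\mathcal O\setminus\mathcal C_2$ contains a Poisson point. For all $u\in\mathcal D_-$, $v\in\mathcal D_+$ and $x\in\mathcal C_4$, each of $T(u,x)$, $T(x,v)$ and $-T(u,v)$ is at most $\Lambda t_r$.

**(O′)** The conclusions of Proposition 8 hold. All $\ell$-cubes meeting $\mathcal C_5$ are good. For all $u\in\mathcal D_-$ and $v\in\mathcal D_+$, both $T(u,x^0)$ and $T(y^0,v)$ are at most $\Lambda t_r$.

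By Lemma 4, $\mathbb P(\mathrm O)$ is close to one for large $\Lambda$, uniformly in large $K$. The probability $\mathbb P^*(\mathrm O')$ is also close to one. For its three parts this follows from Proposition 8, from the $L^2$ bound on $d\mathbb P^*/d\mathbb P$, and from Lemma 4 with FKG, respectively.

Localise both properties, using the ball $\mathcal O$. Call $S$ *favourable* in $\omega$ if (O) holds, and if resampling $\omega\cap\mathcal C_2$ from $\mathbb P^*$ produces (O′) with conditional probability at least $3/4$. This event is determined within distance $Cr$ of $S$. The resampled environment has law $\mathbb P^*$, so we can make the probability of being unfavourable at most any prescribed $p$.

Apply Lemma 2 with $u=k$ and $\xi(S)=\log(1/p)\mathbf 1\{S\text{ unfavourable}\}$. For a small constant $p$, outside a negligible event, the path uses at least $0.8k$ favourable cells.

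Let $\mathcal E_\pm$ be the event that the portion of the path between its first hits of the two faces of $\Sigma$ satisfies $\pm(A-\bar m\ell)\le0$. These two events cover all paths crossing $\Sigma$. So we can choose the sign such that
$$\mathbb P^*\big(Q^{\rm conf}(\mathcal E_\pm)\ge1/2\big)\ge1/2.$$
The event in this display depends only on $\omega\cap\mathcal C_2$. We use this sign in Lemmas 10 and 11.

Let $\omega'$ be obtained from $\omega$ by resampling $\omega\cap\mathcal C_2$ from the *original* Poisson law. If $S$ is favourable in $\omega$, then Cauchy–Schwarz and the $L^2$ bound give
$$\mathbb P\big(\omega'\text{ satisfies (O′) and }Q^{\rm conf}(\mathcal E_\pm)\ge1/2\ \big|\ \omega\big)\ge c_K>0. \tag{19}$$
The constant $c_K$ does not depend on $\varepsilon$ or $\ell$.

Let $\mathcal Z_{\mathcal O}=\mu_n^s(\text{visit }\mathcal O)$. Call $S$ *significant* if $\mu_n^s(S\text{ is used})\ge\ell^{-d-2}\mathcal Z_{\mathcal O}$. A path of range at most $C_0n$ visits the ball $\mathcal O$ of at most $Cr^dn$ cells. We need only consider the polynomially many cells within distance $Cn$ of its starting point. So the $\mathbf P_n$-expected number of these that are used and insignificant is at most $C\ell^{-d-2}r^dn+o(1)\le0.1k$. By Lemma 11,
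$$\sum_S\mathbf P_n(S\text{ is used, favourable and significant})\ge k/2. \tag{20}$$

**Step 2: the highway attracts the path.** Fix $\omega$ in which $S$ is favourable and significant, and fix $\omega'$ as in (19). Primed quantities, and $G$, refer to $\omega'$.

In both environments $\Gamma\le\ell^C$ on $\mathcal O$. We have $|e^{sA}-1|\le C|s|e^{s_0A}$, and masses between points of $\mathcal O$ are at least $e^{-Cr}$. So, by Lemma 1, taking $|s|$ small makes the relative effect of the tilt on $e(x,y)$ and $\mu_{x,y}$ arbitrarily small. This is uniform over such environments and over $x,y\in\mathcal O$ with $|x-y|\ge2$.

Let $o$ be the starting point and $\mathcal B$ the target ball, in the translated coordinates. Put
$$F(z)=e^{\alpha z_1}g^s(o,z),\qquad\bar F(z)=e^{-\alpha z_1}\int_{\mathcal B}g^s(z,y)\,dy.$$
Define two measures.

- $\varphi(dx)$ is $e^{\alpha x_1}$ times the tilted weight of paths from $o$ that first enter $\mathcal C_4$ at $dx$.
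- $\bar\varphi(dy)$ is $e^{-\alpha y_1}$ times the tilted weight of paths, started from Lebesgue measure on $\mathcal B$, that first enter $\mathcal C_3$ at $dy$.

Neither is changed by the resampling. Decompose a path at its first entrance to $\mathcal C_4$ and its last exit from $\mathcal C_3$. The tilted mass of the paths visiting $\mathcal C_3$ in $\omega'$ is
$$\mathcal Z'_{\mathcal C}=\iint\varphi(dx)\,(\hat g^{s})'(x,y)\,\bar\varphi(dy). \tag{21}$$
Given $x$ and $y$, the middle portion is the tilted polymer from $x$ to $y$.

Write $\lesssim$ for inequality up to a factor $e^{C\Lambda t_r}$, with $C$ an absolute constant. This absorbs powers of $\ell$. We have three estimates.

- By (4) and Lemma 1(c), $F(z)\bar F(z)\lesssim\mathcal Z_{\mathcal O}$ for $z\in\mathcal D_\pm$.
- A path using $S$ visits $\mathcal D_-$ and then $\mathcal D_+$. By significance and (O), there are therefore $u\in\mathcal D_-$ and $v\in\mathcal D_+$ with $\mathcal Z_{\mathcal O}\lesssim F(u)\bar F(v)$.
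- By (O) and the Markov property, $|\varphi|\lesssim F(v)$ and $|\bar\varphi|\lesssim\bar F(u)$.

Together they give
$$|\varphi|\lesssim F(u),\qquad|\bar\varphi|\lesssim\bar F(v). \tag{22}$$

Paths from $o$ to $u$ that visit $\mathcal C_4$ contribute at most $|\varphi|\,\ell^Ce^{-\alpha r/2}$ to $F(u)$. By (22) and $t_r\ll r$, this is at most $F(u)/2$. Hence $F'(u)\ge F(u)/2$. Likewise $\bar F'(v)\ge\bar F(v)/2$.

Now route paths through $u,x^0,y^0,v$ in $\omega'$. By (4) and (O′),
$$\mathcal Z'_{\mathcal C}\gtrsim e^GF(u)\bar F(v)\gtrsim e^G\max\big(\mathcal Z_{\mathcal O},\,|\varphi||\bar\varphi|\big).$$
By (13), we can choose $K$ so large that $\Theta$ is much larger than $\Lambda t_r$. Since $G\ge4\Theta$, we get $\mathcal Z'_{\mathcal C}\ge\mathcal Z_{\mathcal O}$. Also, pairs with $\hat g'(x,y)<e^{G-\Theta}$ contribute at most half of (21).

Let $\mathcal W_S$ be the event that the path has a wrong step starting in a good cube, at a point of $\mathcal C_5$ on level $K/2$. Proposition 8 applies to all the remaining pairs in (21). For them, a regular middle portion in $\mathcal E_\pm$ contains such a step. Therefore
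$$(\mu_n^s)'(\mathcal W_S)\ge c_0\mathcal Z'_{\mathcal C}/4.$$

**Step 3: counting.** We have $\mathcal Z_n'\le\mathcal Z_n+\mathcal Z'_{\mathcal C}$, and the function $x\mapsto x(\mathcal Z_n+x)^{\rho-1}$ is increasing. Also $\mathcal Z_{\mathcal O}\le\min(\mathcal Z'_{\mathcal C},\mathcal Z_n)$. So
$$(\mathcal Z'_n)^{\rho-1}(\mu_n^s)'(\mathcal W_S)\ge\frac{c_0}8\mathcal Z_n^{\rho-1}\mathcal Z_{\mathcal O}\ge\frac{c_0}8\mathcal Z_n^{\rho-1}\mu_n^s(S\text{ is used}).$$
Both $\omega$ and $\omega'$ have law $\mathbb P$. Integrating and using (19),
$$\mathbf P_n(\mathcal W_S)\ge\frac{c_0c_K}8\,\mathbf P_n(S\text{ is used, favourable and significant}).$$

Sum over $S$. By (20), the sum is at least $c'_Kn/\ell$, where $c'_K>0$ does not depend on $\varepsilon$ or $\ell$.

On the other hand, one step can witness $\mathcal W_S$ for only boundedly many cells. By Lemmas 10 and 11, the sum is at most $C\varepsilon n/\ell+o(1)$. Choosing $\varepsilon<c'_K/(2C)$ gives a contradiction. ∎

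## 7. Proofs of the main results

**Concentration in Theorem C.** Condition (P) for $d=2$ is Proposition 3. Let $m=m_-=m_+$. Then $\{|A-mn|>\varepsilon n\}$ is negligible for every $\varepsilon>0$.

Given $y$, let $y'$ be the nearest lattice point. Extend a path stopped at $B(y)$ by a portion of duration in $[1,2]$ ending in $B(y')$. This changes $A$ by at most $2$ and costs a bounded factor. Isotropy, Borel–Cantelli over $y'$ and the shape theorem give the stated exponential bound.

By Lemma 1(b), $E_{Q_y}e^{s_0A}\le e^{C|y|}$. Hence $A/|y|\to m$ in $L^1(Q_y)$, almost surely. Hölder's inequality also shows that, for each $\varepsilon>0$ and all sufficiently small $|s|$,
$$\limsup_{|y|\to\infty}\Big|\frac1{|y|}\log E_{Q_y}e^{sA}-sm\Big|\le\varepsilon|s|. \tag{23}$$

**The crossing time for $\lambda>0$.** Take $U\equiv1$, so that $A=H(y)$. Then $|y|^{-1}\log E_{Q_y}e^{sA}\to\alpha(\lambda)-\alpha(\lambda-s)$. By (23), $\alpha'(\lambda)$ exists and equals $m$. This gives (1).

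**The crossing time for $\lambda=0$.** Here $U\equiv1$ is not admissible, and we must control the time spent in large holes. Take $U_R=\mathbf 1\{D\le R\}$, with functional $A_R$ and constant $m_R$.

We claim that, for large $R$, almost surely for all large $j$, every connected set $\mathcal R$ of at most $j$ unit cubes containing the origin satisfies
$$\sum_{z\in\mathcal R}\Gamma(z)\mathbf 1\{D(z)\ge R-d\}\le Cj/R, \tag{24}$$
where cubes are identified with their centres.

Fix a dyadic $k\ge R/4$. If $D(z)\in[k,2k)$, then $z$ lies in an empty cube of the grid of mesh $k/(2d)$. The points of this kind in one such cube contribute at most $Ck^{2d+2}$ to (24). Almost surely, for large $j$, no such cube with $k>\log j$ lies within distance $Cj$ of the origin.

For $k\le\log j$, put $L=k^{2d+3}$ and $q=\lceil j/L\rceil$. The set $\mathcal R$ is covered by a connected union of $Cq$ grid cubes of side $L$. The probability that some such union meets $q$ empty small cubes is at most $(CL^de^{-ck^d})^q\le e^{-q}$. This is summable in $j$ and $k$. So eventually scale $k$ contributes at most $Cj/k$, and summing over $k$ proves (24).

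By Lemma 1(a), almost surely $E_{Q_y}[\text{range}]\le C|y|$ for large $|y|$. So (5) and (24) give
$$\limsup_{|y|\to\infty}\frac1{|y|}E_{Q_y}[H(y)-A_R]\le C/R.$$
Thus $m_R$ increases to a finite limit $m$, and $H(y)/|y|\to m$ in $L^1(Q_y)$, almost surely.

For $s>0$ we have $\alpha(s)-\alpha(0)=-\lim|y|^{-1}\log E_{Q_y}e^{-sH(y)}$. By Jensen this is at most $sm$. By $H(y)\ge A_R$ and (23), it is at least $s(m_R-\varepsilon)$ for small $s$. Hence $\alpha'(0+)=m$. This completes the proof of Theorem C. ∎

**Proof of Theorem A.** For $d=2$, Theorem C applies at every $\lambda\ge0$. A concave function that is differentiable everywhere is $C^1$. Since $\alpha$ is concave and unbounded above, $\alpha'>0$. ∎

**Proof of Corollary B.** We use Sznitman's quenched large deviation principle [S98, §5.4]; see [BL] for general potentials, including truncated ones. It states that, almost surely, under the measure with drift $h$, the variable $Z_t/t$ has good rate function $I(x)-h\cdot x$ up to an additive constant, where
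$$I(x)=\sup_{\lambda\ge0}\big(\alpha(\lambda)|x|-\lambda\big).$$
Now
$$I(x)-h\cdot x\ge|h||x|-h\cdot x-\lambda_h\ge-\lambda_h.$$
Equality holds exactly when $x$ points in the direction of $h$ and $\lambda_h$ attains the supremum. By Theorem A, the latter means $|x|\alpha'(\lambda_h)=1$. So the rate function has a unique minimiser, and the corollary follows. ∎

## References

[A] K. S. Alexander, *Approximation of subadditive functions and convergence rates in limiting-shape results*, Ann. Probab. 25 (1997).

[AB] S. Armstrong, A. Bou-Rabee, *Fluctuation bounds for rotationally invariant first-passage percolation*, arXiv:2610.42124.

[BK] J. van den Berg, H. Kesten, *Inequalities for the time constant in first-passage percolation*, Ann. Appl. Probab. 3 (1993).

[BL] D. Boivin, T. T. H. Lê, *Quenched large deviations for Brownian motion in a random potential*, arXiv:1901.05660.

[BSS] R. Basu, V. Sidoravicius, A. Sly, *Rotationally invariant first passage percolation: concentration and scaling relations*, preprint (2023); and its sequel, arXiv:2604.01214.

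[GHZ] S. Ganguly, M. Hegde, L. Zhang, *van den Berg–Kesten-type correlation inequalities for disjoint polymers in the KPZ universality class*, arXiv:2512.17823.

[IV1] D. Ioffe, Y. Velenik, *Stretched polymers in random environment*, arXiv:1011.0266.

[IV2] D. Ioffe, Y. Velenik, *Self-attractive random walks: the case of critical drifts*, Comm. Math. Phys. 313 (2012).

[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *Differentiability of the shape function in the planar corner growth model*, arXiv:2611.33433.

[K] E. Kosygina, *Crossing speeds of random walks among "sparse" or "spiky" Bernoulli potentials on integers*, arXiv:1212.4447.

[KM] E. Kosygina, T. Mountford, *Crossing velocities for an annealed random walk in a random potential*, arXiv:1103.0515.

[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[NP] C. M. Newman, M. S. T. Piza, *Divergence of shape fluctuations in two dimensions*, Ann. Probab. 23 (1995).

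[O] OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, preprint (2026).

[S95] A.-S. Sznitman, *Crossing velocities and random lattice animals*, Ann. Probab. 23 (1995).

[S96] A.-S. Sznitman, *Distance fluctuations and Lyapounov exponents*, Ann. Probab. 24 (1996).

[S98] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media*, Springer, 1998.

[SZ] J. M. Steele, Y. Zhang, *Nondifferentiability of the time constants of first-passage percolation*, Ann. Probab. 31 (2003).

[W] M. V. Wüthrich, *Fluctuation results for Brownian motion in a Poissonian potential*, Ann. Inst. H. Poincaré Probab. Statist. 34 (1998).

[Wu] L. Wu, *A new modified logarithmic Sobolev inequality for Poisson point processes and several applications*, Probab. Theory Related Fields 118 (2000).

[Zy] N. Zygouras, *Strong disorder in semidirected random polymers*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).
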